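\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\Tt}{\mathcal T_{\rm thick}}
\newcommand{\calC}{\mathcal C}
\newcommand{\calG}{\mathcal G}
\newcommand{\calP}{\mathcal P}
\newcommand{\calV}{\mathcal V}
\newcommand{\calX}{\mathcal X}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\bH}{\mathbf H}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\ep}{\epsilon}
\newcommand{\fb}{\bar f}
\newcommand{\Ub}{\overline U}
\newcommand{\from}{\colon}
\newcommand{\Teich}{Teichm\"uller\ }
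\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Sharp and local rigidity of Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $(K,C)$--quasi-isometric embedding of a \Teich space of complex
dimension at least two into itself is within $O(K(C+\log K))$ of an isometry, and
that this bound is optimal for all $K\geq2$ and $C\geq0$. The same bound holds for
maps defined only on a large ball. As a consequence, rigidity persists when the
additive error is allowed to grow sublinearly.
\end{abstract}
\maketitle

\section{Introduction and statement of the theorems}

Let $S$ be a connected oriented surface of genus ${\sf g}$ with ${\sf p}$ punctures
and complexity $\xi(S)=3{\sf g}+{\sf p}-3$. Let $\T(S)$ be its \Teich space, with the
\Teich metric $d$. Eskin, Masur and Rafi \cite{EMR}, and independently Bowditch
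\cite{Bo2}, proved that when $\xi(S)\geq2$ every quasi-isometry of $\T(S)$ is a
bounded distance from an isometry. Their theorem does not say how the distance depends
on the constants of the quasi-isometry. We determine this dependence up to a constant
factor. We also remove the assumptions that the map is coarsely onto and that it is
defined on the whole space.

A map $f$ between metric spaces is a \emph{$(K,C)$--quasi-isometric embedding} if, for
all $x$ and $y$,
\begin{equation}\label{Eq:QI}
d\big(f(x),f(y)\big)\leq K\,d(x,y)+C
\qquad\text{and}\qquad
d(x,y)\leq K\,d\big(f(x),f(y)\big)+C .
\end{equation}

\begin{theorem}\label{Thm:Main}
Assume $\xi(S)\geq2$. There is a constant $\sA$, depending only on $S$, such that the
following holds for all $K\geq2$ and $C\geq0$.
\begin{enumerate}
\item If $1\leq\xi(S')\leq\xi(S)$ and $f\from\T(S)\to\T(S')$ is a
$(K,C)$--quasi-isometric embedding, then there is an isometry $\Psi$ of $\T(S)$ onto
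$\T(S')$ such that, for all $x$,
\[
d\big(f(x),\Psi(x)\big)\leq\sA\,K\,(C+\log K).
\]
\item There is a bijective $(K,C)$--quasi-isometric embedding $f\from\T(S)\to\T(S)$
such that, for every isometry $\Psi$,
\[
\sup_x\, d\big(f(x),\Psi(x)\big)\geq\sA^{-1}K\,(C+\log K).
\]
\end{enumerate}
\end{theorem}

For self-maps, part (1) follows from a local statement. Let $\Tt$ be the thick part of
$\T(S)$, and let $B(x,R)$ denote a closed ball.

\begin{theorem}\label{Thm:Local}
Assume $\xi(S)\geq2$. For every $K\geq2$ there is $\sM=\sM(S,K)$ with the following
property. Suppose that
\[
R\geq\sM\,\big(C+1+d(x_0,\Tt)\big)
\]
and that $f\from B(x_0,R)\to\T(S)$ is a $(K,C)$--quasi-isometric embedding. Then there
is an isometry $\Psi$ of $\T(S)$ such that
\[
d\big(f(x),\Psi(x)\big)\leq\sA\,K\,(C+\log K)\qquad\text{for all }x\in B(x_0,R/\sM).
\]
\end{theorem}

The condition on $x_0$ reflects the fact that a ball deep in a cusp looks like a ball
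in a product of hyperbolic planes, which is not rigid. Since $\sM$ does not depend on
$C$, the theorem applies to maps whose additive error is unbounded. Fix a base point
$o\in\T(S)$.

\begin{corollary}\label{Cor:Sublinear}
Assume $\xi(S)\geq2$. For every $K\geq2$ there is $\ep>0$ such that the following
holds. Let $u\geq0$ be a nondecreasing function with
$\limsup_{r\to\infty}u(r)/r<\ep$. Suppose that $f\from\T(S)\to\T(S)$ restricts to a
$(K,u(r))$--quasi-isometric embedding on each ball $B(o,r)$. Then there is an isometry
$\Psi$ such that, for all $x$ outside a bounded set,
\[
d\big(f(x),\Psi(x)\big)\leq\sA\,K\,\big(u(\sM\,d(o,x))+\log K\big).
\]
\end{corollary}

In particular, every sublinear bilipschitz self-equivalence of $\T(S)$, in the sense
of Cornulier \cite{Co}, is sublinearly close to an isometry.

\begin{remark}
Definition \eqref{Eq:QI} treats a map and its inverse alike. In \cite{EMR} the lower
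bound is written as $\frac1Kd(x,y)-C\leq d(f(x),f(y))$, which gives \eqref{Eq:QI} with
$KC$ in place of $C$. With that convention, Theorem~\ref{Thm:Main} places the optimal
bound between constant multiples of $K(C+\log K)$ and $K(KC+\log K)$. The linear
dependence on $C$ is then still optimal, but we do not determine the power of $K$ that
multiplies it. Our proof gives no explicit value for $\sM(S,K)$.
\end{remark}

\subsection*{History and related results}
Quasi-isometric rigidity of irreducible symmetric spaces of higher rank is due to
Kleiner and Leeb \cite{KL}. For mapping class groups it is due to Behrstock, Kleiner,
Minsky and Mosher \cite{BKMM} and to Hamenst\"adt \cite{Ha}, and Bowditch \cite{Bo3}
extended it to quasi-isometric embeddings. In \cite{Bo2} Bowditch also showed that two
quasi-isometric \Teich spaces are isometric. We use this for the case $S'\neq S$ of
Theorem~\ref{Thm:Main}. The removal of surjectivity is an instance of a known
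principle, coarse invariance of domain (compare \cite{FS}); we need a local and
quantitative form of it.

The closest quantitative result we know is that of Shchur \cite{Sh}. For geodesically
rich Gromov hyperbolic spaces, he bounds the displacement of a quasi-isometry that
fixes the boundary by an expression of the same shape as ours. His argument uses the
stability of geodesics, which fails in the thin part of \Teich space.

\subsection*{The key estimate}
The sharp bound comes from the following statement. It says that a map with small
linear displacement nearly fixes a point near the center of its domain.

\begin{theorem}\label{Thm:Fixed}
There are $\ep_0>0$ and $\sB$, depending only on $S$, with the following property. Let
$K\geq2$, $C\geq0$, $s=C+\log K$ and $R\geq\sB s$. Let $f\from B(z,R)\to\T(S)$ be a
$(K,C)$--quasi-isometric embedding with $d(x,f(x))\leq\ep_0R$ for all $x$. Then there
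is a point $y$ with
\[
d(z,y)\leq\sB s\qquad\text{and}\qquad d\big(z,f(y)\big)\leq\sB s .
\]
Consequently $d(z,f(z))\leq(K+1)\sB s+C$.
\end{theorem}

\subsection*{Outline of the proof}
Section~\ref{Sec:Background} collects the results we quote. In Section~\ref{Sec:Onto}
we replace a coarse map by a Lipschitz map, at a cost of $O(C+1)$, and we show that
embeddings are locally coarsely onto.

Theorem~\ref{Thm:Fixed} is proved in Section~\ref{Sec:Fixed}. From the work of
McMullen \cite{Mc} and Gromov \cite{Gr} we obtain, for every point $z$, a harmonic form
$h$ of middle degree that decays exponentially away from $z$. A map close to the
identity nearly preserves the cohomological pairing $\int h\wedge *h$, and it distorts
$L^2$--norms by at most $e^{O(s)}$. Hence $h$ and its pullback must overlap within
distance $O(s)$ of $z$. This is a quantitative use of the quasi-isometry invariance of
$L^2$--cohomology \cite{Pa}, and it treats thick and thin points alike.

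In Section~\ref{Sec:Cusps} we find the isometry, working in an asymptotic cone at any
scale that is large compared with $C$. The order of the steps (rank, local splitting,
cusps, curve complex) is that of \cite{EMR}. The use of cones and of dimension follows
\cite{KL,BM,Bo2}. Ivanov's theorem on automorphisms of the curve complex is replaced by
the finite rigid sets of Aramayona and Leininger \cite{AL}, which makes the argument
local. The upper bounds are assembled in Section~\ref{Sec:Proofs}, and the examples are
built in Section~\ref{Sec:Sharp}.

\section{Background}\label{Sec:Background}

We write $\T=\T(S)$ and $n=\xi(S)\geq2$. The letter $A$ denotes a constant that depends
only on $S$ and $o$, and that may change from one occurrence to the next. It never
depends on $K$ or $C$. The \Teich spaces of the twice-punctured torus and the
five-times-punctured sphere are isometric, so we assume that $S$ is not the former. See
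\cite{FM} for basic \Teich theory.

\subsection{Isometries}
Let $G$ be the isometry group of $\T$. By \cite{Ro,EK}, it is the extended mapping
class group modulo the kernel of its action on the curve complex $\calC(S)$.

\begin{theorem}[\cite{AL}]\label{Thm:AL}
The complex $\calC(S)$ is an increasing union of finite subcomplexes
$\calX_1\subset\calX_2\subset\cdots$ such that every injective simplicial map
$\calX_i\to\calC(S)$ is the restriction of a unique element of $G$.
\end{theorem}

\subsection{Complex geometry}\label{Sec:Complex}
The facts in this subsection also hold when $n=1$. By Teichm\"uller's theorem, $B(x,r)$
is the image of a closed Euclidean $2n$--ball under a homeomorphism that takes
diameters to geodesics through $x$, and $\T$ is homeomorphic to $\R^{2n}$. The metric
$d$ is the Kobayashi metric, normalized so that the disc has curvature $-4$. For each
$z\in\T$, the Bers embedding followed by a linear map is a holomorphic embedding
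\begin{equation}\label{Eq:Bers}
\beta_z\from\T\to\C^n,\qquad\beta_z(z)=0,\qquad
\{|w|<1/A\}\subset\beta_z(\T)\subset\{|w|<1\}.
\end{equation}
This follows from Nehari's bounds \cite[\S2]{Mc} and John's ellipsoid theorem.

\begin{theorem}[\cite{Mc}]\label{Thm:McMullen}
There is a complete K\"ahler metric on $\T$, bilipschitz to $d$, with bounded sectional
curvature and injectivity radius bounded below, whose K\"ahler form is the differential
of a bounded $1$--form.
\end{theorem}

Volumes, norms of forms and the Hodge star refer to this metric; balls refer to $d$.
Let $D=\mathrm d+\mathrm d^*$ and $\Delta=D^2$. By Gromov \cite[Theorem 1.4.A]{Gr},
there is $\lambda>0$ such that
\begin{equation}\label{Eq:Gap}
\|D\psi\|\geq\lambda\|\psi\|
\end{equation}
for every $L^2$--form $\psi$ in the domain of $D$ that has no component of degree $n$.

We use three standard consequences of bounded geometry. First, a ball of radius $r$ has
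volume at most $Ae^{Ar}$, and for $K\geq1$ it is covered by at most $Ae^{Ar}K^{2n}$
balls of radius $1/K$. Second, every harmonic form $h$ satisfies
\begin{equation}\label{Eq:Mean}
|h(x)|^2\leq A\int_{B(x,1)}|h|^2 .
\end{equation}
Third, $\T$ is bilipschitz to a simplicial complex of bounded valence made of unit
regular simplices \cite{At,Bo4}.

Finally, $\T$ is hierarchically hyperbolic. By \cite[Theorem A and
Proposition 1.1]{HHP}, it is therefore quasi-isometric to an \emph{injective} metric
space. A Lipschitz map into such a space extends to any larger domain with the same
constant.

\subsection{Product regions}
Let $\ell_x(\alpha)$ and $\Ext_x(\alpha)$ be the hyperbolic and extremal lengths of a
curve $\alpha$ at $x$. Their logarithms are $2$--Lipschitz in $x$, and the two lengths
are comparable when either is small. Fix a small $\ell_0>0$. For a multicurve $\Gamma$,
let $\T_\Gamma$ be the set where every curve of $\Gamma$ has length at most $\ell_0$.
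Fenchel--Nielsen coordinates give a homeomorphism
\[
\Pi_\Gamma\from\T_\Gamma\to\prod_{\alpha\in\Gamma}H_\alpha\times\prod_W\T(W).
\]
Here $W$ ranges over the components of $S\setminus\Gamma$ other than pairs of pants.
The factor $H_\alpha$ is a horoball in the hyperbolic plane $\HH$ of curvature $-4$, in
which the distance to the boundary is $\frac12\log(\ell_0/\ell_x(\alpha))$.

\begin{theorem}[\cite{Mi1}]\label{Thm:Product}
If the product has the sup metric, then $\Pi_\Gamma$ changes distances by at most $A$.
\end{theorem}

We also use two by-products of Minsky's proof. A curve in $W$ has the same extremal
length at $x$ and at the coordinate $x_W$, up to a bounded factor. A change of the
auxiliary Fenchel--Nielsen system alters each coordinate by a bounded amount, up to an
isometry of that factor. The next facts are standard consequences of this description,
the theorem of Bers and Mumford compactness.
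\begin{enumerate}
\item[(P1)] Every point is within $A$ of $\T_P$ for some pants decomposition $P$.
\item[(P2)] If all curves of $P$ have length $\ell_0$ at $x$, then there is
$g\in\Mod(S)$ with $d(x,go)\leq A$ and with $g^{-1}P$ in a fixed finite set.
\item[(P3)] The distance from $x$ to $\Mod(S)o$ is within $A$ of
$\frac12\log(1/\min_\alpha\ell_x(\alpha))$.
\end{enumerate}

Fix a finite symmetric generating set of $\Mod(S)$, and two pants decompositions $P_0$
and $Q_0$ that together fill $S$.

\begin{lemma}\label{Lem:Easy}
\begin{enumerate}
\item For all $x$, we have
$d(o,x)\leq\frac12\log\max_{\alpha\in P_0\cup Q_0}\Ext_x(\alpha)+A$.
\item For $r\geq A$, every nontrivial $\Psi\in G$ moves some point of $B(o,r)$ by more
than $r/2$.
\item Every $g\in\Mod(S)$ is joined to the identity by an edge path in the Cayley graph
whose vertices $g'$ satisfy $d(o,g'o)\leq A\,d(o,go)+A$.
\end{enumerate}
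\end{lemma}

\begin{proof}
(1) By Kerckhoff's formula \cite{Ke}, there is a measured foliation $\nu$ with
$\Ext_o(\nu)=1$ and $\Ext_x(\nu)=e^{-2d(o,x)}$. By compactness, $i(\nu,\alpha)\geq1/A$
for some $\alpha\in P_0\cup Q_0$. Now use
$i(\nu,\alpha)^2\leq\Ext_x(\nu)\Ext_x(\alpha)$.

(2) The element $\Psi$ moves some curve $\alpha$ of the finite complex $\calX_1$. By
Theorem~\ref{Thm:Product}, there is $x\in B(o,r)$ at which $\alpha$ has length at most
$Ae^{-2r}$ and all other curves have length at least $1/A$. Then
$\ell_{\Psi x}(\alpha)\geq1/A$, so $d(x,\Psi x)\geq r-A$.

(3) A resolution of a hierarchy \cite{MM} gives a path along which the subsurface
distances satisfy $d_Y(1,g')\leq d_Y(1,g)+A$ for all $Y$. For every large threshold,
Rafi's formula \cite{Ra} says that $d(o,go)$ is comparable, up to additive and
multiplicative errors, to the sum of those $d_Y(1,g)$ that exceed the threshold, with
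logarithms taken for annuli. Apply it to $g$ with one threshold and to $g'$ with a
threshold larger by $A$.
\end{proof}

\subsection{Asymptotic cones}
Fix a non-principal ultrafilter $\omega$. An \emph{asymptotic cone} of a metric space is
an ultralimit of rescalings by $1/\lambda_j$, where $\lambda_j\to\infty$, with arbitrary
base points. ``Almost every $j$'' refers to $\omega$. A cone of $\HH$ is a complete
$\R$--tree in which every point is the center of a tripod with infinite legs. We call
any such tree \emph{branching}.
\begin{enumerate}
\item[(C1)] A homeomorphism between products of $n$ branching trees is a product of
homeomorphisms, up to a permutation of the factors \cite{KL,KKL}.
\item[(C2)] Compact subsets of a cone of $\T(W)$ have topological dimension at most
$\xi(W)$ \cite{Bo1,Bo2}.
\item[(C3)] If a point of a cone of $\T(W)$ is represented by points in a fixed
$\Mod(W)$--orbit, then it lies on a line and separates the two halves of that line in
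the cone.
\end{enumerate}
For (C3), take the limit of translates of a fixed pseudo-Anosov axis. By Minsky's
contraction theorem \cite{Mi2}, the closest point projections converge to a continuous
retraction onto the line that is locally constant off the line.

\section{Embeddings are coarsely onto}\label{Sec:Onto}

We first show that coarse maps into \Teich space can be made Lipschitz. The first two
results use only \S\ref{Sec:Complex}, so they apply to every $\T(S')$ with
$1\leq\xi(S')\leq n$.

\begin{lemma}\label{Lem:Retract}
Embed $\T$ isometrically in the Banach space $E=\ell^\infty(\T)$. There is an
$A$--Lipschitz map $p\from E\to\T$ and an $A$--Lipschitz homotopy $\T\times[0,1]\to\T$
from the identity to $p|_\T$.
\end{lemma}

\begin{proof}
We begin with a filling property. Let $\sigma$ be a standard simplex, or the product of
one with an interval. For every $L$ there is $L'$ such that each $L$--Lipschitz map
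$\partial\sigma\to\T$, with image of diameter at most $L$, extends to an
$L'$--Lipschitz map on $\sigma$. Indeed, the image lies in a ball of radius $L$, which
is contractible. So the map is null-homotopic in a subcomplex of the triangulation of
$\T$ with a bounded number of simplices. It is also homotopic, by a uniformly Lipschitz
homotopy, to a simplicial map on a subdivision of $\partial\sigma$ that depends only on
$L$. There are finitely many such simplicial data up to isomorphism, and each has a
piecewise linear filling.

Let $N\subset\T$ be a maximal $1$--separated set, and take a quasi-isometry from $\T$
to an injective space. Its restriction to $N$ is Lipschitz, so it extends to a
Lipschitz map on $E$. Composing with a quasi-inverse gives a coarsely Lipschitz map
$q\from E\to N$ that moves points of $\T$ by at most $A$. For $v\in N$, set
\[
\psi_v(e)=\max\big\{0,\,1-d(e,q^{-1}(v))\big\}.
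\]
At each $e$ these numbers sum to at least $1$. The set of $v$ with $\psi_v(e)>0$ lies
within $A$ of $q(e)$, and so it has bounded cardinality. After normalization, the
$\psi_v$ define a Lipschitz map from $E$ to the Rips complex of $N$ at a bounded scale.
This complex has bounded valence. Using the filling property on one skeleton at a time,
extend the inclusion $N\to\T$ to a map on the Rips complex that is uniformly Lipschitz
on simplices.

The composition $p\from E\to\T$ is locally Lipschitz with a uniform constant, hence
Lipschitz. It moves points of $\T$ by at most $A$. The homotopy is obtained by applying
the filling property inductively to the cells $\sigma\times[0,1]$, where $\sigma$ is a
simplex of the triangulation of $\T$.
\end{proof}

\begin{proposition}\label{Prop:Approx}
Let $Z\subset\T$ and $K\geq1$, and let $f\from Z\to\T(S')$ satisfy the first inequality
of \eqref{Eq:QI}. There is an $AK$--Lipschitz map $F\from Z\to\T(S')$ within $A(C+1)$
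of $f$. If $S'=S$ and $f$ moves points by at most $r$, then $F$ is homotopic to the
inclusion by an $A(K+C+r)$--Lipschitz homotopy whose tracks have length at most
$A(C+r+1)$.
\end{proposition}

\begin{proof}
Regard $f$ as a map into the space $E$ associated to $\T(S')$. Replace each coordinate
function $\varphi$ of $f$ by $x\mapsto\inf_y\{\varphi(y)+Kd(x,y)\}$. This gives a
$K$--Lipschitz map $\tilde f\from Z\to E$ within $C$ of $f$. Let $F=p\circ\tilde f$.
For the last statement, concatenate the homotopy of Lemma~\ref{Lem:Retract} with
$p\big((1-t)x+t\tilde f(x)\big)$.
\end{proof}

\begin{lemma}\label{Lem:Borsuk}
Let $1\leq\xi(S')\leq n$. Let $F\from B(x,R)\to\T(S')$ be continuous, with
$F(a)\neq F(b)$ whenever $d(a,b)\geq R$. Then $\xi(S')=n$, and the image of $F$
contains the component of $F(x)$ in the complement of $F(\partial B(x,R))$.
\end{lemma}

\begin{proof}
Identify $B(x,R)$ with the Euclidean unit ball as in \S\ref{Sec:Complex}, and $\T(S')$
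with a linear subspace of $\R^{2n}$. For $t\in[0,1]$, the map $a\mapsto F(a)-F(-ta)$
does not vanish on the boundary sphere, because $d(a,-ta)\geq R$. At $t=1$ it is odd,
so it has odd degree by Borsuk's theorem. Taking $t=0$, we see that $F$ has nonzero
degree at $F(x)$. So its image contains the component of $F(x)$ in
$\R^{2n}\setminus F(\partial B(x,R))$, which is open in $\R^{2n}$.
\end{proof}

\begin{proposition}\label{Prop:Onto}
Let $1\leq\xi(S')\leq n$ and $R\geq AK(C+1)$. Let $f\from B(x,R)\to\T(S')$ be a
$(K,C)$--quasi-isometric embedding. Then $\xi(S')=n$, and every point of
$B(f(x),R/2K)$ is within $A(C+1)$ of the image of $f$.
\end{proposition}

\begin{proof}
Take $F$ from Proposition~\ref{Prop:Approx}. By the assumption on $R$, it is within
$R/16K$ of $f$, and $d(F(a),F(b))\geq3R/4K$ whenever $d(a,b)\geq R$. The connected set
$B(f(x),R/2K)$ therefore contains $F(x)$ and avoids $F(\partial B(x,R))$. Apply
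Lemma~\ref{Lem:Borsuk}.
\end{proof}

\begin{remark}
Suppose that $f\from\T\to\T(S')$ is only a coarse embedding. It is coarsely Lipschitz,
since $\T$ is geodesic, and Lemma~\ref{Lem:Borsuk} with $R\to\infty$ shows that $F$ is
onto. Hence $f$ is a quasi-isometry, and Theorem~\ref{Thm:Main} applies to it.
\end{remark}

\section{Nearly fixed points}\label{Sec:Fixed}

In this section we prove Theorem~\ref{Thm:Fixed}. The decay estimate in the next lemma
is obtained by Agmon's method of exponential weights \cite{Ag}.

\begin{lemma}\label{Lem:Form}
There is $\delta>0$ such that, for every $z\in\T$, there is a real $n$--form $h$ with
$\mathrm dh=\mathrm d{*h}=0$, $\|h\|=1$ and
\begin{equation}\label{Eq:Decay}
\int_{\T\setminus B(z,r)}|h|^2\leq Ae^{-2\delta r}\qquad\text{for all }r\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa=\beta_z^*(\mathrm dw_1\wedge\dots\wedge\mathrm dw_n)$. It is a holomorphic
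form of top degree, so $D\kappa=0$. For any $Z\subset\T$, the integral of $|\kappa|^2$
over $Z$ is a fixed multiple of the Euclidean volume of $\beta_z(Z)$. By
\eqref{Eq:Bers} and the Schwarz lemma, $\beta_z(B(z,1))$ contains a Euclidean ball of
radius $1/A$. Therefore
\[
\|\kappa\|\leq A\qquad\text{and}\qquad\int_{B(z,1)}|\kappa|^2\geq1/A .
\]

Let $\chi\from\T\to[0,1]$ be a $1$--Lipschitz function that equals $1$ on $B(z,1)$ and
is supported in $B(z,2)$. The form $v=D(\chi\kappa)$ is supported in $B(z,2)$, has norm
at most $A$, and has components only in degrees $n\pm1$. By \eqref{Eq:Gap}, we can
define $b=\Delta^{-1}v$, again in degrees $n\pm1$. Put
\[
h_0=\chi\kappa-Db .
\]
Then $Dh_0=0$. So $h_0$ is an $L^2$ harmonic form, and by \eqref{Eq:Gap} it has degree
$n$. Since $\langle h_0,\kappa\rangle=\langle\chi\kappa,\kappa\rangle\geq1/A$, we have
$\|h_0\|\geq1/A$.

Let $\varphi=\delta\min\{d(z,\cdot),N\}$, where $\delta$ is small enough that
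$|\mathrm d\varphi|\leq\lambda/2$, and let $\psi=e^\varphi b$. Let $c$ denote Clifford
multiplication by $\mathrm d\varphi$, so that $|cb|=|\mathrm d\varphi|\,|b|$. We have
$D\psi=e^\varphi(Db+cb)$ and $D(e^{2\varphi}b)=e^{2\varphi}(Db+2cb)$. It follows that
\[
\|D\psi\|^2=\operatorname{Re}\langle\Delta b,e^{2\varphi}b\rangle+\|c\psi\|^2
\leq A\|\psi\|+\tfrac14\lambda^2\|\psi\|^2 .
\]
Together with \eqref{Eq:Gap}, this bounds $\|\psi\|$ and $\|D\psi\|$ independently of
$N$ and $z$. Hence $\|e^\varphi Db\|\leq A$. Letting $N\to\infty$ gives
$\|e^{\delta d(z,\cdot)}h_0\|\leq A$. Take $h$ to be the larger of the real and
imaginary parts of $h_0$, normalized.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Fixed}]
We choose $\ep_0<1$ first and $\sB$ afterwards. Since $s\geq\log2$, we may take $\sB$
large enough that $C+1\leq\ep_0R$. Proposition~\ref{Prop:Approx} gives an
$AK$--Lipschitz map $F$ within $A(C+1)$ of $f$. It also gives an $A(K+R)$--Lipschitz
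homotopy $J$ from the inclusion to $F$, with tracks of length at most $A\ep_0R$. Let
$h$ be the form of Lemma~\ref{Lem:Form} at $z$.

\subsection*{Step 1: the pairing is nearly preserved}
The homotopy formula, which holds for Lipschitz maps in the sense of distributions,
gives
\[
F^*h-h=\mathrm d\theta,\qquad\theta=\int_0^1\iota_{\partial_t}J^*h\,\mathrm dt .
\]
We have $|\theta(x)|\leq A(K+R)^n\sup_{B(x,A\ep_0R)}|h|$. By \eqref{Eq:Mean}, Fubini's
theorem and the bound on the volume of balls,
\[
\|\theta\|\leq A(K+R)^ne^{A\ep_0R}.
\]
Let $\chi$ be a cutoff function that equals $1$ on $B(z,R/2)$, is supported in the
interior of $B(z,R)$, and has $|\mathrm d\chi|\leq A$. Since $*h$ is closed,
\eqref{Eq:Decay} gives
\[
\Big|\int\chi\,F^*h\wedge*h-\int\chi|h|^2\Big|
=\Big|\int\mathrm d\chi\wedge\theta\wedge*h\Big|
\leq A(K+R)^ne^{A\ep_0R-\delta R/2}.
\]
Fix $\ep_0$ so that the exponent is at most $-\delta R/4$. We have $K\leq e^s$ and
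$R\geq\sB s$. So for large $\sB$ the right side is at most $1/4$, and
$\int\chi|h|^2\geq3/4$. As $|F^*h|\leq AK^n\,|h|\circ F$, we conclude that
\begin{equation}\label{Eq:Overlap}
\int_{B(z,R)}\big(|h|\circ F\big)\,|h|\geq\frac1{AK^n}\geq e^{-As}.
\end{equation}

\subsection*{Step 2: the pullback is bounded}
For $w\in\T$, the set $F^{-1}(B(w,1))$ is contained in $f^{-1}(B(w,A(C+1)))$. The
latter ball is covered by $e^{As}$ balls of radius $1/K$. By the second inequality of
\eqref{Eq:QI}, the $f$--preimage of each of these has diameter at most $C+2$. Hence
$\vol F^{-1}(B(w,1))\leq e^{As}$. By \eqref{Eq:Mean} and Fubini's theorem, for
measurable $Z\subset B(z,R)$,
\begin{equation}\label{Eq:Pullback}
\int_Z|h|^2\circ F\leq e^{As}\int_{\{w\,:\,d(w,F(Z))\leq1\}}|h|^2 .
\end{equation}

\subsection*{Step 3: the two forms overlap near $z$}
For $r>1$, let $Z_1$ and $Z_2$ be the subsets of $B(z,R)$ on which $d(z,x)>r$ and
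$d(z,F(x))>r$, respectively. The Cauchy--Schwarz inequality, \eqref{Eq:Decay} and
\eqref{Eq:Pullback} give
\[
\int_{Z_i}\big(|h|\circ F\big)\,|h|\leq e^{As-\delta r},\qquad i=1,2 .
\]
Take $r$ to be a large multiple of $s$. By \eqref{Eq:Overlap}, the sets $Z_1$ and $Z_2$
do not cover $B(z,R)$. Any point $y$ outside both has the required properties, after
increasing $\sB$. Finally,
$d(z,f(z))\leq d(z,f(y))+Kd(y,z)+C$.
\end{proof}

\section{Cusps are preserved}\label{Sec:Cusps}

The aim of this section is the following approximate form of Theorem~\ref{Thm:Local}.

\begin{proposition}\label{Prop:Cone}
Fix $K$. Let $f_j\from B(o,R_j)\to\T$ be $(K,C_j)$--quasi-isometric embeddings, and
suppose that $\lambda_j/(C_j+1)\to\infty$ and $R_j/\lambda_j\to\infty$. Then there are
$\Psi_j\in G$ with
\[
\lim_\omega\ \frac1{\lambda_j}\sup_{x\in B(o,\lambda_j)}d\big(f_j(x),\Psi_j(x)\big)=0 .
\]
\end{proposition}

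Let $X$ and $X'$ be the cones of $\T$ at scale $\lambda_j$ with base points $o$ and
$f_j(o)$. The maps $f_j$ converge to a $K$--bilipschitz map $\fb\from X\to X'$, which
is onto by Proposition~\ref{Prop:Onto}.

Suppose that $d(f_j(o),\Mod(S)o)/\lambda_j\to\infty$ along $\omega$. By (P3) and
Theorem~\ref{Thm:Product}, $X'$ is then a product of two nontrivial geodesic spaces.
Such a product has no cut point, whereas $X$ has one by (C3). So this does not happen.
After composing the $f_j$ with mapping classes, we may assume that $X'=X$.

\subsection*{Charts in the cone}
In this section a \emph{curve} is a sequence of curves on $S$, up to agreement for
almost every $j$. The same convention applies to multicurves and subsurfaces. Actual
curves on $S$ are called \emph{ordinary}. The \emph{height} of $\alpha$ at $x\in X$ is
\[
\tau_\alpha(x)=\lim_\omega\frac1{\lambda_j}
\max\Big\{0,\ \frac12\log\frac1{\ell_{x_j}(\alpha_j)}\Big\}.
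\]
It is a $1$--Lipschitz function. The curves of positive height at $x$ form a multicurve
$\Gamma(x)$. For a multicurve $\Gamma$, the set
$U_\Gamma=\{x:\Gamma\subset\Gamma(x)\}$ is open. If it is nonempty, then
Theorem~\ref{Thm:Product} gives isometries
\[
\Ub_\Gamma=\prod_{\alpha\in\Gamma}\bH_\alpha\times\prod_WX(W),\qquad
U_\Gamma=\prod_{\alpha\in\Gamma}\bH^+_\alpha\times\prod_WX(W).
\]
Here $X(W)$ is a cone of $\T(W)$, the tree $\bH_\alpha$ is a cone of $H_\alpha$, and
$\bH_\alpha^+$ is its part of positive height. The set $\bH^+_\alpha$ is convex and open
in a cone of $\HH$. Each of its points is the center of a tripod in $\bH_\alpha$ whose
endpoints have height zero.

A \emph{fiber} is a subset obtained by fixing all coordinates but one. By the remarks
after Theorem~\ref{Thm:Product}, fibers do not depend on the auxiliary choices, and they
are compatible for $\Gamma\subset\Gamma'$. Namely, for $\alpha\in\Gamma$, an
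$\alpha$--fiber of $\Ub_{\Gamma'}$ is an $\alpha$--fiber of $\Ub_\Gamma$. For
$\alpha\in\Gamma'$ inside $W$, it is contained in a $W$--fiber of $\Ub_\Gamma$. Also,
the height of a curve in $W$ can be read from the coordinate $x_W$.

We call $U_\Gamma$ a \emph{chart} if every $W$ has complexity one. A chart is a product
of $n$ convex open subsets of branching trees. A point is \emph{regular} if it lies in
a chart, and \emph{singular} otherwise. Thus $x$ is singular exactly when
$S\setminus\Gamma(x)$ has a component of complexity at least two.

\subsection*{Rank and local factors}

\begin{lemma}\label{Lem:Regular}
The maps $\fb$ and $\fb^{-1}$ take regular points to regular points.
\end{lemma}

\begin{proof}
We treat $\fb$; the inverse is the same. Suppose that $x$ is regular and $y=\fb(x)$ is
singular. Write $U_{\Gamma(y)}=Y\times X(W)$ with $\xi(W)\geq2$. By (C2), compact
subsets of $Y$ have dimension at most $n-\xi(W)\leq n-2$. No curve in $W$ has positive
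height at $y_W$. So by (P3) and (C3), the set $Y\times\{y_W\}$ separates, in
$U_{\Gamma(y)}$, pairs of points arbitrarily close to $y$.

Let $V$ be a small ball about $x$ in a chart, with $\fb(V)\subset U_{\Gamma(y)}$. Choose
such a pair in $\fb(V)$. Their preimages lie in a product $Q\subset V$ of $n$
nondegenerate arcs. The compact set $Q\cap\fb^{-1}(Y\times\{y_W\})$ disconnects the
$n$--cube $Q$, so it has dimension at least $n-1$ \cite[Chapter IV]{HW}. But it embeds
in $Y$, which is a contradiction.
\end{proof}

By a \emph{product map} we mean a product of maps between factors, up to a permutation
of the factors. The next lemma is the analogue in the cone of the local splitting
theorem of \cite{EMR}.

\begin{lemma}\label{Lem:Split}
A bilipschitz homeomorphism $F$ between open subsets of charts is locally a product map.
If its domain is a whole chart, then it is a product map.
\end{lemma}

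\begin{proof}
Let $L$ be the bilipschitz constant. Let $B$ be a small ball, such that $B$ and $F(B)$
have neighborhoods of definite size in the domain and the range. We claim that for
every $\ep>0$ there is $r_\ep>0$ such that, for all $x\in B$ and $r\leq r_\ep$, some
permutation $\sigma$ has this property:
\begin{quote}
if $a,b\in B(x,r)$ differ only in coordinate $i$, then $F(a)$ and $F(b)$ differ by at
most $\ep r$ in every coordinate other than $\sigma(i)$.
\end{quote}
If not, take counterexamples with $r\to0$, rescale by $1/r$, and pass to an ultralimit.
The result is a bilipschitz homeomorphism between products of branching trees that is
not a product map. This contradicts (C1).

Let $\ep<1/2L$. A segment of length $r/2$ in an $i$--th fiber has an image of diameter
greater than $\ep r$, so it determines $\sigma(i)$. Hence $\sigma$ is locally constant
in $(x,r)$. It is therefore independent of $x$, $r$ and $\ep$. Now let $a,b\in B$ differ
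only in coordinate $i$, and divide $[a,b]$ into pieces of length $r\leq r_\ep$. In each
coordinate other than $\sigma(i)$, the points $F(a)$ and $F(b)$ differ by at most
$\ep\,d(a,b)$. As $\ep$ is arbitrary, $F$ is a product map on $B$. The last statement
follows because a chart and its fibers are connected.
\end{proof}

\subsection*{Maximal cusps are permuted}
A \emph{coordinate arc} is an injective path $[0,1)\to X$ of regular points that locally
lies in a fiber of a chart. By Lemma~\ref{Lem:Split} applied to the identity, the choice
of chart does not matter. By Lemmas~\ref{Lem:Regular} and~\ref{Lem:Split}, $\fb$ and
$\fb^{-1}$ preserve coordinate arcs.

Suppose that $\Gamma$ has $n-1$ curves, so that there is a single $W$, of complexity
one. The $W$--fibers of the chart $U_\Gamma$ are complete, hence closed in $X$. An
injective path that locally lies in a fiber cannot change factors. Therefore:
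\begin{equation}\label{Eq:Stay}
\text{a coordinate arc that starts along a $W$--fiber of $U_\Gamma$ stays in that fiber.}
\end{equation}

Let $\calP$ be the set of pants decompositions $P$ with $U_P\neq\emptyset$.

\begin{lemma}\label{Lem:Cusp}
For each $P\in\calP$ there is $P'\in\calP$ with $\fb(U_P)=U_{P'}$, and $\fb$ restricts
to a product homeomorphism $\Ub_P\to\Ub_{P'}$.
\end{lemma}

\begin{proof}
Let $x$ be regular. We claim that $\Gamma(x)$ is a pants decomposition if and only if no
coordinate arc starting at $x$ converges to a singular point.

Suppose $\Gamma(x)=P$ is a pants decomposition. An arc that starts along the
$\alpha$--fiber starts along a $W$--fiber of $U_{P\setminus\{\alpha\}}$. By
\eqref{Eq:Stay} it stays in this closed set of regular points.

Otherwise $S\setminus\Gamma(x)$ has a component $W$ of complexity one. Since $n\geq2$,
it has a boundary curve $\beta\in\Gamma(x)$. Lower the $\beta$--coordinate of $x$ to
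height zero, keeping the other coordinates fixed. At the endpoint, the curves of
positive height are those of $\Gamma(x)\setminus\{\beta\}$. The complementary component
that contains $W$ then has complexity at least two, so the endpoint is singular.

This proves the claim, and so $\fb$ preserves the union of the sets $U_P$. These sets
are open, connected and disjoint, so $\fb$ permutes them. By Lemma~\ref{Lem:Split}, it
is a product map on each. Being bilipschitz, it is also a product map on the closure.
\end{proof}

Let $\phi_P\from P\to P'$ be the bijection such that $\fb$ takes $\alpha$--fibers onto
$\phi_P(\alpha)$--fibers.

\begin{lemma}\label{Lem:Agree}
If $P,Q\in\calP$ share a multicurve $\Gamma$ of $n-1$ curves, then $\phi_P=\phi_Q$ on
$\Gamma$.
\end{lemma}

\begin{proof}
Let $\Gamma'=\phi_P(\Gamma)$. Every $W$--fiber of $U_\Gamma$ meets $U_P$, and it does so
in the fiber of the remaining curve of $P$. Applying \eqref{Eq:Stay} in $U_{\Gamma'}$ to
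the images of arcs in these fibers, we get $\fb(U_\Gamma)\subset U_{\Gamma'}$. The same
argument for $\fb^{-1}$ gives equality. By Lemma~\ref{Lem:Split}, $\fb$ is a product map
on $U_\Gamma$. Its permutation of the factors can be read in $U_P$ or in $U_Q$.
\end{proof}

\subsection*{The map on curves is induced by an isometry}
Let $\calG$ be the set of sequences $g=(g_j)$ in $\Mod(S)$ that define a point
$go=(g_jo)$ of $X$. A \emph{corner} of $\Ub_P$ is a point at which all heights vanish.
If $g\in\calG$ and $P$ is ordinary, then $gP\in\calP$ and $go$ is a corner of
$\Ub_{gP}$. By (P2), every element of $\calP$, together with any one of its corners,
arises in this way.

\begin{lemma}\label{Lem:Induced}
There are $\Psi_j\in G$ such that $\phi_P(\alpha)=(\Psi_j\alpha_j)_j$ for all
$P\in\calP$ and $\alpha\in P$.
\end{lemma}

\begin{proof}
For $g\in\calG$ and an ordinary curve $\alpha$, choose an ordinary pants decomposition
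$P_\alpha$ containing $\alpha$, and set
\[
\phi_g(\alpha)=\phi_{gP_\alpha}(g\alpha).
\]
Any two choices of $P_\alpha$ are related by finitely many replacements of a single
curve other than $\alpha$. So $\phi_g(\alpha)$ is independent of the choice, by
Lemma~\ref{Lem:Agree}. In particular, $\phi_g$ takes disjoint curves to disjoint curves.

The map $\phi_g$ is injective. Indeed, if $\phi_g(\alpha)=\gamma$, then $\fb$ takes the
$g\alpha$--fiber through $go$ onto the $\gamma$--fiber of $\Ub_{\{\gamma\}}$ through
$\fb(go)$. So $\gamma$ determines the first fiber, and $g\alpha$ is the only curve that
has positive height somewhere on it.

It follows that, for each $i$ and almost every $j$, the map
$\alpha\mapsto\phi_g(\alpha)_j$ is an injective simplicial map $\calX_i\to\calC(S)$. By
Theorem~\ref{Thm:AL}, it is the restriction of an element of $G$. We must show that
these elements fit together as $g$ varies. For this we first express $\phi_P$ by a rule
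that refers to one index $j$ at a time.

Given $j$, an ordinary $P$ and $\alpha\in P$, let $x$ be a closest point to $o$ at which
all curves of $P$ have length $e^{-2\lambda_j}$. Let $x'$ be obtained from $x$ by
changing the Fenchel--Nielsen length of $\alpha$ to $e^{-4\lambda_j}$. Among the curves
of length at most $\ell_0$ at $f_j(x)$, let $\Phi_j(P,\alpha)$ be one whose horoball
coordinate differs most between $f_j(x)$ and $f_j(x')$. If this does not make sense,
define $\Phi_j(P,\alpha)$ arbitrarily. For $P\in\calP$ and $\alpha\in P$, these choices
give two distinct points of an $\alpha$--fiber of $U_P$. Hence
\[
\phi_P(\alpha)=\big(\Phi_j(P_j,\alpha_j)\big)_j .
\]

For $\varphi\in\Mod(S)$, let $\Psi_j(\varphi)\in G$ be the unique element that takes
$\varphi\alpha$ to $\Phi_j(\varphi P_\alpha,\varphi\alpha)$ for every vertex $\alpha$ of
$\calX_1$. If there is no such element, take the identity. The $\calX_i$ exhaust
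$\calC(S)$, so by uniqueness on $\calX_1$,
\begin{equation}\label{Eq:Psi}
\phi_g(\alpha)=\big(\Psi_j(g_j)\,g_j\alpha\big)_j
\qquad\text{for all $g\in\calG$ and all ordinary $\alpha$.}
\end{equation}
If $a$ is a generator of $\Mod(S)$, then $\phi_{ga}(\alpha)=\phi_g(a\alpha)$. Applying
\eqref{Eq:Psi} to the vertices of $\calX_1$, we obtain
\begin{equation}\label{Eq:Step}
\Psi_j(g_ja)=\Psi_j(g_j)\qquad\text{for almost every }j .
\end{equation}

Put $\Psi_j=\Psi_j(1)$. Suppose that some $g\in\calG$ has $\Psi_j(g_j)\neq\Psi_j$ for
almost every $j$. The path from $1$ to $g_j$ given by Lemma~\ref{Lem:Easy}(3) then has
an edge $(g'_j,g'_ja_j)$ along which the function $\Psi_j(\cdot)$ changes. We have
$g'\in\calG$, and $a_j$ is almost everywhere equal to a single generator. This
contradicts \eqref{Eq:Step}. The lemma now follows from \eqref{Eq:Psi}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Cone}]
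The sequence $(\Psi_j)$ takes $P_0$ to an element of $\calP$, and more generally
$\fb(o)$ lies in the closures of $U_{\Psi P_0}$ and $U_{\Psi Q_0}$. A point of these two
closures is represented by a sequence $y_j$ at which the curves of
$\Psi_j(P_0\cup Q_0)$ have extremal length at most $e^{o(\lambda_j)}$. By
Lemma~\ref{Lem:Easy}(1), $d(y_j,\Psi_jo)=o(\lambda_j)$. So $(\Psi_j)$ defines an
isometry of $X$. Replacing $f_j$ by $\Psi_j^{-1}f_j$, we may assume that every $\phi_P$
is the identity. We must show that $\fb$ is the identity.

For $g\in\calG$, the point $\fb(go)$ lies in $\Ub_{gP_0}\cap\Ub_{gQ_0}$. By the same use
of Lemma~\ref{Lem:Easy}(1), it equals $go$. Thus $\fb$ fixes all corners. On
$\Ub_P=\prod\bH_\alpha$, it is a product of self-homeomorphisms of the trees
$\bH_\alpha$, and each of these fixes all points of height zero. Every other point of
$\bH_\alpha$ is the center of a tripod spanned by such points, so it is fixed as well.
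By (P1), the sets $\Ub_P$ cover $X$. Hence $\fb$ is the identity. Applying this to a
sequence of points of $B(o,\lambda_j)$ that nearly maximize the displacement proves the
proposition.
\end{proof}

\section{Proofs of the upper bounds}\label{Sec:Proofs}

\begin{proof}[Proof of Theorem~\ref{Thm:Local}]
First let $x_0=o$. We claim that there is $M=M(S,K)$ such that, whenever
$R\geq M^2(C+1)$, the map $f$ is within $\ep_0R/2M$ of some $\Psi\in G$ on $B(o,R/M)$.
Otherwise there is a counterexample $f_j$ with $M=j$ for every $j$. Taking
$\lambda_j=R_j/j$ then contradicts Proposition~\ref{Prop:Cone}.

Suppose in addition that $R/2M\geq\sB(C+\log K)$. For each $z\in B(o,R/2M)$,
Theorem~\ref{Thm:Fixed} applies to $\Psi^{-1}f$ on $B(z,R/2M)$. It gives
\[
d\big(f(z),\Psi(z)\big)\leq AK(C+\log K),
\]
where $A$ does not depend on $K$. Both conditions on $R$ hold when $R$ is at least a
constant, depending on $S$ and $K$, times $C+1$.

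For general $x_0$, precompose $f$ with a mapping class so that
$d(x_0,o)\leq d(x_0,\Tt)+A\leq AR/\sM$. If $\sM$ is large, then
$B(o,R/2)\subset B(x_0,R)$ and $B(x_0,R/\sM)\subset B(o,R/4M)$. Apply the first case to
$B(o,R/2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Sublinear}]
Take $\ep<1/2\sM$. For all large $r$, Theorem~\ref{Thm:Local} gives $\Psi_r\in G$ that
is within $\sA K(u(r)+\log K)$ of $f$ on $B(o,r/\sM)$. For $r\leq r'\leq2r$, the element
$\Psi_r^{-1}\Psi_{r'}$ moves the points of this ball by at most
$2\sA K(2\ep r+\log K)$. This is less than $r/2\sM$ if $\ep$ is small and $r$ is large.
By Lemma~\ref{Lem:Easy}(2), $\Psi_r=\Psi_{r'}$. So $\Psi_r$ is eventually equal to a
single isometry $\Psi$. Now take $r=\sM\,d(o,x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}(1)]
By Proposition~\ref{Prop:Onto}, $f$ is coarsely onto. So $\T(S)$ and $\T(S')$ are
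quasi-isometric, and by \cite{Bo2} they are isometric. We may therefore assume $S'=S$.
The preceding proof, with $u\equiv C$, gives one isometry $\Psi$ that is within
$\sA K(C+\log K)$ of $f$ on $B(o,r/\sM)$ for all large $r$.
\end{proof}

\section{The bound is sharp}\label{Sec:Sharp}

We build examples in the product $\HH^n$ of $n$ hyperbolic planes and transplant them
deep into a cusp. The additive error in Theorem~\ref{Thm:Product} would be multiplied by
$K$, so we need a bilipschitz comparison instead.

\begin{lemma}\label{Lem:Transplant}
Let $f_0$ be a compactly supported homeomorphism of $\HH^n$ that satisfies
\eqref{Eq:QI} with constants $(k,c)$, where $k\geq1$, and that moves some point by $L$.
Then there is a compactly supported homeomorphism of $\T$ that satisfies \eqref{Eq:QI}
with constants $(Ak,Ac)$ and moves some point by at least $L/A$.
\end{lemma}

\begin{proof}
Fix a pants decomposition $P$. Consider the partial compactification of the quotient of
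$\T$ by the Dehn twists about $P$. The point at which all of $P$ is pinched has a
neighborhood that is a polydisc, in which the nodal surfaces form the coordinate
hyperplanes \cite{HK}. Its preimage $\calV\subset\T$ is biholomorphic to $\HH^n$, and it
contains every point at which all curves of $P$ are sufficiently short. So $\calV$
contains balls $B(y,R+1)$ with $R$ arbitrarily large.

The Kobayashi metric of $\calV$ is the sup metric of $\HH^n$, and it is at least that of
$\T$. A holomorphic map from the unit disc to $\T$ whose center goes to $B(y,R)$ takes
the subdisc of radius $\tanh1$ into $\calV$. So on $B(y,R)$ the two infinitesimal
metrics agree up to the factor $\coth1<2$. Hence the two distances agree up to a factor
of $2$ on $B(y,R/3)$.

Conjugate $f_0$ by an isometry of $\HH^n$ so that it is supported in $B(y,R_0)$, where
$R_0$ does not depend on $R$. Take $R\geq15R_0$, and extend by the identity. The
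inequalities hold for pairs of points in $B(y,R/3)$. For every other pair, the distance
changes by a factor of at most $2$.
\end{proof}

We now give $\HH^n$ the Riemannian product metric with factors of curvature $-1$, which
changes distances by a bounded factor. In Fermi coordinates this metric is
$\sum_i(\cosh^2t_i\,\mathrm du_i^2+\mathrm dt_i^2)$. Given $k,\rho,\Lambda\geq1$, write
\[
u=u_1,\qquad w=(t_1,t_2,u_3,t_3,\dots,u_n,t_n),\qquad
\zeta=(u_2/\Lambda,\,w)\in\R^{2n-1},\qquad r=|\zeta| .
\]
Then $|\mathrm dr|\leq\min\{1,\,1/\Lambda+|w|/r\}$. Let $\Phi=\Phi(r)$ equal $k\rho$ for
$r\leq1$, vanish for $r\geq\rho+1$, and be linear in between. Let
$\chi\from\R\to[0,1]$ be supported in a compact interval $I$, with $\chi(0)=1$ and
$|\chi'|\leq1/(2k\rho)$. Define the shear
\[
\Sigma(u,\zeta)=\big(u+\chi(u)\Phi(r),\ \zeta\big).
\]
It is a compactly supported homeomorphism, and it moves the origin a distance $k\rho$.

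\begin{lemma}\label{Lem:Shear}
The map $\Sigma$ satisfies \eqref{Eq:QI} with constants $(4k,4\rho)$.
\end{lemma}

\begin{proof}
Both $\Sigma$ and $\Sigma^{-1}$ have the form $x\mapsto T_{b(x)}x$, where $T_b$ is the
isometry $u\mapsto u+b$. Since $|\chi'\Phi|\leq1/2$ and $|\mathrm d\Phi|\leq k$, the
function $b$ is $3k$--Lipschitz in both cases. It vanishes where $|t_1|>\rho+1$. If
$b(x)\neq0$, then
\[
d\big(T_{b(x)}x,T_{b(y)}y\big)\leq d\big(T_{b(x)}x,T_{b(y)}x\big)+d(x,y)
\leq|b(x)-b(y)|+2(\rho+1)+d(x,y).
\]
The case $b(y)\neq0$ is symmetric, and the remaining case is trivial.
\end{proof}

The map $\Sigma$ is far from being $O(k)$--bilipschitz, because a shear at distance $t_1$
from the axis is magnified by $\cosh t_1$. We correct this by rearranging each level set
of $r$. The correction uses the second factor of $\HH^n$, and so it needs $n\geq2$.

\begin{lemma}\label{Lem:Bilipschitz}
Let $\Lambda=e^{\rho+2}$ and $k=\Lambda^6$. There is a compactly supported
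$Ak$--bilipschitz homeomorphism of $\HH^n$ that moves the origin a distance
$k\rho\geq\frac1{18}k\log k$.
\end{lemma}

\begin{proof}
Let $e=(1,0,\dots,0)\in\R^{2n-1}$. Let $M_\sigma$ be the M\"obius flow on the unit
sphere that multiplies $\tan(\vartheta/2)$ by $\exp(-\sigma)$, where $\vartheta$ is the
angle from $e$. The map $M_\sigma$ is $\exp(\sigma)$--bilipschitz, and the flow has
speed at most $1$. Put $\sigma_0=\log(4\Lambda^4)$. Every unit vector either is within
angle $\Lambda^{-2}$ of $-e$, or is sent by $M_{\sigma_0}$ to within angle
$\Lambda^{-2}$ of $e$.

Choose compactly supported $1$--Lipschitz functions $\chi_1$ and $\chi_2$ with values in
$[0,1]$, such that $\chi_1=1$ on $I$, $\chi_2=1$ on $[0,\rho+1]$, and $\chi_2=0$ beyond
$\rho+2$. Define
\[
\Theta(u,\zeta)=\big(u,\ r\,M_{\sigma_0\chi_1(u)\chi_2(r)}(\zeta/r)\big),
\]
with $\Theta(u,0)=(u,0)$. This map preserves $u$ and $r$, and it is
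$A\Lambda^4$--bilipschitz for the Euclidean metric in the coordinates $(u,\zeta)$. On
$\{r\leq\rho+2\}$ we have $\cosh t_i\leq\Lambda$, so Euclidean lengths and true lengths
agree there up to a factor of $\Lambda^2$. Hence $\Theta$ is $A\Lambda^6$--bilipschitz.

Let $f_0=\Theta\circ\Sigma$. It equals $\Theta$ for $u\notin I$. For $u\in I$ it has the
form
\[
f_0(u,\zeta)=\big(u+\chi(u)\Phi(r),\ \Theta_0(\zeta)\big),
\]
where $\Theta_0$ preserves $r$ and does not depend on $u$. Let $y=f_0(x)$.
Differentiating, and using $|\chi'\Phi|\leq1/2$ and $|\partial_u|=\cosh t_1$, we get
almost everywhere
\begin{align*}
\|\mathrm d_xf_0\|&\leq A\Lambda^6+\cosh t_1(y)\,|\mathrm d\Phi|(x),\\
\|\mathrm d_yf_0^{-1}\|&\leq A\Lambda^6+2\cosh t_1(x)\,|\mathrm d\Phi|(y).
\end{align*}

The last terms vanish unless $1\leq r\leq\rho+1$. In that range, both points satisfy
$\cosh t_1\leq\Lambda$ and $|\mathrm d\Phi|\leq k$. By the choice of $\sigma_0$, at least
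one of them has $|w|\leq r\Lambda^{-2}\leq1$. At that point, $\cosh t_1\leq2$ and
$|\mathrm d\Phi|\leq2k/\Lambda$. Whichever point it is, both products
$\cosh t_1(y)|\mathrm d\Phi|(x)$ and $\cosh t_1(x)|\mathrm d\Phi|(y)$ are at most $2k$.
Thus $f_0$ is $Ak$--bilipschitz. It agrees with $\Sigma$ at the origin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}(2)]
All our examples equal the identity outside a compact set. By Lemma~\ref{Lem:Easy}(2),
they are at infinite distance from every nontrivial isometry. So it suffices to bound
the displacement from below.

Suppose first that $K$ is larger than a suitable constant depending on $S$.
Lemmas~\ref{Lem:Transplant} and~\ref{Lem:Bilipschitz}, with $k=K/A$, give a
$K$--bilipschitz homeomorphism with displacement at least $K\log K/A$. This is enough
when $C\leq A$. When $C\geq A$, Lemmas~\ref{Lem:Transplant} and~\ref{Lem:Shear}, with
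$k=K/A$ and $\rho=C/A$, also give a $(K,C)$--quasi-isometry with displacement at least
$KC/A^2$. We take the better of the two examples.

For bounded $K$, we need displacement comparable to $C+1$. Exchanging two points at
distance $C/2$ gives a $(1,C)$--quasi-isometry with displacement $C/2$. A fixed
nontrivial compactly supported diffeomorphism that is $C^1$--close to the identity is
$2$--bilipschitz and has a definite displacement. Again we take the better of the two.
\end{proof}

\end{document}
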